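\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,braket}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\val}{val}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bp}{\mathbf p}

\title{The Spectral Form Factor of Dual-Unitary Circuits\\
up to Times Proportional to the System Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider Floquet brickwork circuits on $2L$ qudits of dimension $d$, built from dual-unitary gates and subject to arbitrarily weak quenched on-site disorder. Bertini, Kos and Prosen showed, for qubits and for one family of gates with $d>2$, that the spectral form factor $K(t,L)$ tends to the random matrix value $t$ when $L\to\infty$ at fixed $t$. We prove that $|K(t,L)-t|\le d^{4t}e^{-c(L-1)}$, with $c>0$ independent of $t$ and $L$. This holds for every $d$ and for all dual-unitary gates other than dressed SWAPs. The ramp is therefore present in a finite chain up to times proportional to its length. The main step is a spectral gap for the space transfer matrix that is uniform in $t$. We also identify the group generated by the evolution in the space direction. This gives the exact limiting law of the traces of powers of the Floquet operator at fixed times, the random matrix values of the higher moments of the form factor, and a central limit theorem for $1\ll t\ll L$.
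\end{abstract}

\section{Introduction: The spectral ramp in a finite chain}

The quantum chaos conjecture \cite{CVG,BGS} asserts that chaotic systems share their spectral correlations with random matrices. For a periodically driven system without anti-unitary symmetries the reference is the circular unitary ensemble (CUE), and the simplest prediction is the \emph{ramp}: the spectral form factor (SFF) equals the time $t$. In locally interacting chains the ramp can be derived in the limit of large local dimension \cite{CDC}. At fixed local dimension, the available proofs rest on dual-unitarity \cite{BKP19}, that is, on unitarity of the evolution in both time and space.

The first such proof was given by Bertini, Kos and Prosen for the self-dual kicked Ising model \cite{BKP18}. In Ref.~\cite{BKP21}, which is our starting point, they established
\begin{equation}\label{eq:old}
\lim_{L\to\infty}K(t,L)=t\qquad\text{for each fixed }t .
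\end{equation}
Their theorem covers the interacting dual-unitary gates on qubits and, for $d>2$, the gates obtained by dressing a SWAP with an Ising phase and one-site unitaries. Ippoliti \cite{Ippoliti} recently treated open boundaries and transferred the result to a static Hamiltonian; see \cite{BCP,Bertini26} for reviews. The higher moments of the SFF were conjectured in \cite[Sec.~5.2]{BKP21} to take their CUE values, and were studied for the kicked Ising model in \cite{Flack,GS}.

Equation \eqref{eq:old} does not say how long the chain must be for the ramp to be visible at time $t$. This depends on the gap of a transfer matrix of size $d^{4t}$, which could in principle close as $t$ grows. Numerical data for the kicked Ising model indicate that it stays open \cite{BKP18}, but we know of no proof for any model in this class. Here we prove that the gap is bounded below uniformly in $t$ for the circuits of \cite{BKP21}, and in fact for all interacting dual-unitary gates in any dimension. We obtain
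\begin{equation}\label{eq:new}
|K(t,L)-t|\le d^{4t}\,e^{-c(L-1)}\qquad\text{for all }t,L\ge1 ,
\end{equation}
together with analogous estimates for the higher moments.

Read in the space direction, the model is a random circuit on a ring of $2t$ qudits. For circuits made of \emph{independent} random gates, strong gap estimates are known \cite{CHH}, including a gap independent of the size \cite{BH}. They do not apply here, because quenched disorder makes all gates in a layer \emph{equal}: a layer has a bounded number of random parameters, however large $t$ is. Our proof adapts an argument of Burger and Shalom on relative property (T) \cite{Burger,Shalom}, and combines it with a comparison of diagonal unitaries in two complementary bases, an idea used for unitary designs in \cite{Nakata}.

Section~\ref{sec:basic} sets up the problem, Sec.~\ref{sec:main} states the results, and Sec.~\ref{sec:proofs} proves them. Section~\ref{sec:disc} examines the hypotheses and lists what remains open.

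\section{Basic concepts}\label{sec:basic}

\subsection{Floquet circuits and dual-unitary gates}

Fix $d\ge2$ and label the canonical basis of $\mathbb C^d$ by $\Z_d$. On a periodic chain with sites $y=1,\dots,2L$ we consider, as in \cite{BKP21}, the Floquet operator
\begin{equation}\label{eq:floquet}
\mathbb U_L=\Big(\bigotimes_y w_y\Big)\Big(\prod_{x=1}^L W_{2x,2x+1}\Big)
\Big(\bigotimes_y u_y\Big)\Big(\prod_{x=1}^L U_{2x-1,2x}\Big),
\end{equation}
with $U,W\in\mathrm U(d^2)$ and $u_y,w_y\in\SU(d)$. The dual $\tilde U$ of a two-site operator $U$ is defined by
\begin{equation}\label{eq:dual}
\bra{j\,l}\tilde U\ket{i\,k}=\bra{i\,j}U\ket{k\,l}.
\end{equation}
A gate is \emph{dual-unitary} if both $U$ and $\tilde U$ are unitary. We call it \emph{interacting} if it is not of the form $S(v\otimes v')$, where $S$ is the SWAP and $v,v'\in\mathrm U(d)$.

\medskip\noindent\textbf{Assumption A.} $U$ and $W$ are dual-unitary and interacting.\medskip

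We fix the phases of the gates so that $\det\tilde U=\det\tilde W=1$. This only multiplies $\mathbb U_L$ by a deterministic phase.

\subsection{Local disorder and the spectral form factor}

\noindent\textbf{Assumption B.} The pairs $(u_y,w_y)$ are independent. Their law depends only on the parity of $y$ and is not singular with respect to the Haar measure of $\SU(d)\times\SU(d)$.\medskip

This includes the measures of \cite{BKP21}, in particular densities supported in an arbitrarily small neighbourhood of the identity. Both assumptions are in force unless stated otherwise. We write
\begin{equation}
Z(t,L)=\tr\mathbb U_L^t,\qquad K(t,L)=\E\,|Z(t,L)|^2 .
\end{equation}
For the CUE of dimension $d^{2L}$ the SFF is $\min(t,d^{2L})$. As the dimension grows, the traces of the powers of a CUE matrix converge to independent centred complex Gaussians of variance $t$ \cite{DS}, whose absolute moments of order $2n$ are $n!\,t^n$.

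\subsection{Space-time duality}

We use the duality of \cite{Akila,BKP21} in the following form. Let $\cH=\cH_A\otimes\cH_B$ be the Hilbert space of $2t$ qudits $A_\tau,B_\tau$, $\tau\in\Z_t$. Its basis vectors are $\ket{a,b}$, where $a,b$ belong to the group $\cR$ of sequences $\Z_t\to\Z_d$. Let $(\sigma a)_\tau=a_{\tau+1}$. A sequence is \emph{aperiodic} if its $t$ shifts are distinct, and \emph{periodic} otherwise. For a two-site unitary $V$ and $j\in\Z$ define the \emph{layer}
\begin{equation}
\Lambda_j(V)=\prod_{\tau\in\Z_t}V_{A_\tau,B_{\tau+j}} .
\end{equation}
Each $\Lambda_j$ is a homomorphism, and all of them agree on the subgroup $H=\SU(d)\otimes\SU(d)$ of $\SU(d^2)$.

In the tensor network for $\tr\mathbb U_L^t$, the gates cut the world line of a site into $2t$ segments. Name them so that their order in time is $\dots,B_\tau,U,A_\tau,W,B_{\tau+1},\dots$. The segments $A_\tau$ then carry $u_y$ and the segments $B_\tau$ carry $w_y$. Contracting the network from left to right gives
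\begin{equation}\label{eq:walk}
Z(t,L)=\tr(g_L\cdots g_1),\qquad
g_x=\Lambda_1(S\tilde WS)\,\Lambda_0(h_{2x})\,\Lambda_0(\tilde U)\,\Lambda_0(h_{2x-1}),
\end{equation}
where $h_{2x}=u_{2x}\otimes w_{2x}^T$ and $h_{2x-1}=u_{2x-1}^T\otimes w_{2x-1}$. The $g_x$ are i.i.d.\ elements of
\[
G_t=\text{the closed group generated by }\Lambda_0(V),\ \Lambda_1(V),\quad V\in\SU(d^2).
\]

For a finite-dimensional unitary representation $\rho$ of $G_t$, let $\mathbb T_\rho=\E\,\rho(g_1)$ be the \emph{transfer matrix} and $\mathbb P_\rho$ the orthogonal projector onto the invariant vectors. Then $\|\mathbb T_\rho\|\le1$ and $\mathbb T_\rho\mathbb P_\rho=\mathbb P_\rho\mathbb T_\rho=\mathbb P_\rho$. The main example is the representation $\rho_n$ given by
\begin{equation}\label{eq:conj}
g\cdot X=g^{\otimes n}X(g^\dagger)^{\otimes n},\qquad X\in\End(\cH^{\otimes n}),
\end{equation}
with the scalar product $\langle X,Y\rangle=\tr X^\dagger Y$ and norm $\|X\|_2$. By \eqref{eq:walk},
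\begin{equation}\label{eq:moments}
\E\,|Z(t,L)|^{2n}=\tr\mathbb T_{\rho_n}^L .
\end{equation}

\subsection{Translations and momentum sectors}

All layers commute with the translation $\Pi\ket{a,b}=\ket{\sigma a,\sigma b}$. Let $\cW_k$, $k\in\Z_t$, be its eigenspace with eigenvalue $e^{2\pi ik/t}$, and let $N_k=\dim\cW_k$. For $\tau\neq0$ we have $\tr\Pi^\tau=d^{2\gcd(\tau,t)}\le d^t$. Since $(t-1)d^{-t}\le1/4$, it follows that
\begin{equation}\label{eq:dims}
\frac34\,\frac{d^{2t}}{t}\le N_k\le\frac54\,\frac{d^{2t}}{t}.
\end{equation}
The operator $D=\Lambda_1(S)\Lambda_0(S)$ shifts the two sublattices in opposite directions:
\begin{equation}\label{eq:D}
D\ket{a,b}=\ket{\sigma a,\sigma^{-1}b},\qquad D\Lambda_j(V)D^{-1}=\Lambda_{j+2}(V).
\end{equation}
Up to a phase $D$ belongs to $G_t$. Hence $\Lambda_j(V)\in G_t$ for all $j$ and all $V\in\SU(d^2)$.

\section{Statement of the main results}\label{sec:main}

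\subsection{The SFF at finite $L$}

We first remove the dependence on the gates and on the disorder. For a vector $\xi$ in a representation $\rho$ put
\begin{equation}
\delta(\xi)=\max_{j\in\{0,1\},\ V\in\SU(d^2)}\|\rho(\Lambda_j(V))\xi-\xi\| .
\end{equation}
This is a seminorm whose kernel consists of the invariant vectors.

\begin{lemma}\label{lem:compare}
There is $\gamma>0$, depending only on $U$, $W$ and the laws of the disorder, such that for all $t$, $\rho$ and $\xi$
\[
\|\mathbb T_\rho^2\xi\|^2\le\|\xi\|^2-\gamma\,\delta(\xi)^2 .
\]
\end{lemma}

Two tasks remain: to find the invariant vectors, and to bound $\delta$ from below on their complement. The first is solved in all representations at once by identifying the group.

\begin{theorem}\label{thm:group}
If $(d,t)\neq(2,2)$, then $G_t=\prod_{k\in\Z_t}\SU(\cW_k)$.
\end{theorem}

In particular the commutant of $G_t$ is spanned by the $t$ translations, which is Theorem~1 of \cite{BKP21}. In the terminology of \cite{Marvian}, the layers are semi-universal. For invariance under one-site translations, nearest-neighbour interactions are known not to be universal \cite{KWC,ZZKS}, and simulations suggest that only the phases between sectors are missing \cite{LPM}.

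The second task is the core of the paper.

\begin{theorem}\label{thm:gap}
For all $d\ge2$ and $n\ge1$ there is $\kappa_n=\kappa_n(d)>0$ such that, for \emph{every} $t\ge1$ and every $X\in\End(\cH^{\otimes n})$,
\[
\delta(X)\ge\kappa_n\,\|X-\mathbb P_{\rho_n}X\|_2 .
\]
\end{theorem}

Combining the three statements gives our main result.

\begin{corollary}\label{cor:ramp}
Let $d\ge2$ and let the circuit \eqref{eq:floquet} satisfy Assumptions A and B. There is $c>0$, independent of $t$ and $L$, such that
\[
|K(t,L)-t|\le d^{4t}e^{-c(L-1)}\qquad\text{for all }t,L\ge1 .
\]
In particular, $K(t,L)=t+O(e^{-cL/2})$ uniformly for $1\le t\le cL/(8\log d)$.
\end{corollary}

No parametrisation of the gates is used, which matters because dual-unitary gates have not been classified for $d>2$. The requirement that both gates be interacting is necessary (Sec.~\ref{sec:necessary}).

\subsection{Fluctuations of the SFF}

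At fixed time the whole limiting distribution can be written down.

\begin{corollary}\label{cor:law}
Let $I$ be a finite set of times, with $2\notin I$ if $d=2$. As $L\to\infty$,
\[
\big(Z(t,L)\big)_{t\in I}\longrightarrow\Big(\sum_{k\in\Z_t}\tr V_{t,k}\Big)_{t\in I}
\]
in distribution. Here the $V_{t,k}$ are independent, and $V_{t,k}$ is Haar distributed in the group $\SU(N_k)$ of the sector $k$ at time $t$.
\end{corollary}

This law is bounded, so it is not Gaussian. However, exponentially many of its moments are Gaussian, and each is approached at a rate independent of $t$.

\begin{corollary}\label{cor:moments}
For all integers $n,n'\ge0$ there is $c_{n,n'}>0$, independent of $t$ and $L$, such that
\[
\Big|\E\big[Z(t,L)^n\,\overline{Z(t,L)}^{\,n'}\big]-\delta_{nn'}\,n!\,t^n\Big|
\le d^{2(n+n')t}\,e^{-c_{n,n'}(L-1)}
\]
whenever $(d,t)\ne(2,2)$ and $\max(n,n')<3d^{2t}/(4t)$. Consequently, if $t\to\infty$ and $t/L\to0$, then $Z(t,L)/\sqrt t$ converges in distribution to a standard complex Gaussian.
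\end{corollary}

For $n=n'$ this proves the formula conjectured in \cite[Sec.~5.2]{BKP21} in the stated range. Without restrictions that formula is false (Sec.~\ref{sec:exception}).

\section{Proofs}\label{sec:proofs}

\subsection{Proof of Lemma \ref{lem:compare}}

\emph{Disorder average.} Let $\mu$ be the law of $h_y$ on $H$, let $\mathbb O=\int\rho(\Lambda_0(h))\,d\mu(h)$, and let $P$ project onto the $H$-invariant vectors. By Assumption B, $\mu\ge f\,dh$ for a bounded $f\ge0$ with positive integral. The law of $h^{-1}h'$, with $h,h'$ independent samples of $\mu$, therefore dominates a continuous density that is positive at the identity. Since $H$ is compact and connected, some convolution power of this law, say the $m$-th, dominates $\epsilon_0\,dh$ with $0<\epsilon_0<1$. Thus $(\mathbb O^\dagger\mathbb O)^m$ has norm at most $1-\epsilon_0$ on the range of $1-P$. So there is $\lambda<1$, valid for both parities of $y$ and independent of $t$ and $\rho$, such that
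\begin{equation}\label{eq:O}
\|\xi\|^2-\|\mathbb O\xi\|^2\ge(1-\lambda^2)\|(1-P)\xi\|^2,\qquad
\|\mathbb O\xi-\xi\|\le2\|(1-P)\xi\| .
\end{equation}

\emph{Bounded generation.} Let $V$ be $\tilde U$ or $S\tilde WS$. We claim that, for some $\ell$, every element of $\SU(d^2)$ is a product of at most $\ell$ elements of $H\cup V^{-1}HV$. The argument is that of \cite{Brylinski}.

Suppose first that $V$ normalises the Lie algebra $\mathfrak h$ of $H$. It then permutes the two simple ideals of $\mathfrak h$. Hence $V$ or $SV$ normalises $\End(\mathbb C^d)\otimes1$ and is a tensor product. By \eqref{eq:dual}, $\tilde U=v\otimes v'$ would give $U$ rank one, while $\tilde U=S(v\otimes v')$ would give $U=S(v'\otimes v^T)$. Assumption A excludes both cases, and the same holds for $W$. Therefore $V^{-1}\mathfrak hV\not\subset\mathfrak h$.

Conjugate the elements of $\mathfrak h\cup V^{-1}\mathfrak hV$ by all words in $H\cup V^{-1}HV$. The span of the results is $H$-invariant and strictly contains $\mathfrak h$. The quotient $\mathfrak{su}(d^2)/\mathfrak h\cong\mathfrak{su}(d)\otimes\mathfrak{su}(d)$ is irreducible under $H$, so the span is $\mathfrak{su}(d^2)$. Choose a basis $Y_1,Y_2,\dots$ among these conjugates. The products $\prod_ie^{s_iY_i}$, $s_i\in\mathbb R$, are words of bounded length and cover a neighbourhood of the identity. A finite power of this neighbourhood is $\SU(d^2)$, which proves the claim.

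\emph{Two steps of the transfer matrix.} Write $\mathbb T_\rho=\mathsf W\,\mathbb O_{\rm e}\,\mathsf U\,\mathbb O_{\rm o}$, following the four factors in \eqref{eq:walk}. Define $\epsilon\ge0$ by $(1-\lambda^2)\epsilon^2=\|\xi\|^2-\|\mathbb T_\rho^2\xi\|^2$. In the computation of $\mathbb T_\rho^2\xi$, an averaging operator is applied to each of
\[
\xi_0=\xi,\qquad\xi_1=\mathsf U\mathbb O_{\rm o}\xi_0,\qquad\xi_2=\mathsf W\mathbb O_{\rm e}\xi_1 .
\]
By \eqref{eq:O}, $\|(1-P)\xi_i\|\le\epsilon$ for $i=0,1,2$. It follows that $\|\xi_1-\mathsf U\xi\|\le2\epsilon$ and $\|\xi_2-\mathsf{WU}\xi\|\le4\epsilon$. Elements of $H$ thus move $\xi$, $\mathsf U\xi$ and $\mathsf{WU}\xi$ by at most $2\epsilon$, $6\epsilon$ and $10\epsilon$, respectively.

By bounded generation with $V=\tilde U$, every layer in $\Lambda_0(\SU(d^2))$ moves $\xi$ by at most $6\ell\epsilon$. In particular $\|\mathsf U\xi-\xi\|\le6\ell\epsilon$, so $H$ moves $\mathsf W\xi$ by at most $(10+12\ell)\epsilon$. Bounded generation with $V=S\tilde WS$ now controls the layers $\Lambda_1$, and $\delta(\xi)\le22\ell^2\epsilon$. The lemma follows with $\gamma=(1-\lambda^2)/(22\ell^2)^2$.\qed

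\subsection{Proof of Theorem \ref{thm:group}}

The case $t=1$ is immediate, so let $t\ge2$. Representations of $\SU(d^2)$ have determinant one, hence $G_t\subset\prod_k\SU(\cW_k)$. It suffices to show that the complexified Lie algebra $\mathfrak g\subset\End(\cH)$ of $G_t$ contains each $\mathfrak{sl}(\cW_k)$, extended by zero on the other sectors. Note that $\mathfrak g$ is closed under taking adjoints. Put $\Sym(O)=\sum_{\tau\in\Z_t}\Pi^\tau O\Pi^{-\tau}$. By \eqref{eq:D}, $\mathfrak g$ contains $\Sym(O_{A_0,B_j})$ for every traceless two-site operator $O$ and every $j$.

\emph{Controlled operators.} We use the commutator trick of Barrington \cite{Barrington}, which was applied to cellular automata with two tracks by Salo \cite{Salo}. Regard functions $f$ on $\cR$ as diagonal operators on $\cH_A$. Consider those $f$ for which $\Sym(f\otimes s_{B_0})\in\mathfrak g$ for all $s\in\mathfrak{sl}(d)$. They form a vector space containing the functions of a single entry $a_j$. This space is closed under products, because commutators span $\mathfrak{sl}(d)$ and
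\[
[\Sym(f\otimes s_{B_0}),\Sym(f'\otimes s'_{B_0})]=\Sym(ff'\otimes[s,s']_{B_0}).
\]
Hence it contains all functions. The same holds with the sublattices exchanged. So for all $a,b\in\cR$, $j\in\Z_t$ and $s\in\mathfrak{sl}(d)$,
\begin{equation}\label{eq:controlled}
\Sym\big(\ket a\!\bra a\otimes s_{B_j}\big)\in\mathfrak g,\qquad
\Sym\big(s_{A_j}\otimes\ket b\!\bra b\big)\in\mathfrak g .
\end{equation}

\emph{One symmetrised matrix unit.} Let $e_j\in\cR$ have entry $1$ at $j$ and $0$ elsewhere, and let $s^+=\ket1\!\bra0$. Since $(d,t)\neq(2,2)$, there is a traceless diagonal $d\times d$ matrix $\varphi$ with $\chi:=\varphi_{11}+(t-1)\varphi_{00}\ne0$. Consider the elements
\[
M_1=\Sym(\ket{e_0}\!\bra{e_0}\otimes s^+_{B_1}),\quad
M_2=\Sym(s^+_{A_0}\otimes\ket{e_0}\!\bra{e_0}),\quad
M_3=\Sym(\ket0\!\bra0\otimes\varphi_{B_0})
\]
of $\mathfrak g$, where $0$ in $M_3$ is the zero sequence. Direct multiplication gives
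\[
M_1M_2=\Sym\big(\ket{e_0,e_0+e_1}\!\bra{0,e_0}\big),\qquad
M_2M_1=\Sym\big(\ket{e_0+e_1,e_1}\!\bra{e_0,0}\big).
\]
Moreover $[M_3,M_1M_2]=-\chi M_1M_2$ and $[M_3,M_2M_1]=0$. Since $[M_1,M_2]\in\mathfrak g$, both products belong to $\mathfrak g$.

\emph{Further matrix units.} Put $z_0=(e_0,0)$ and
\[
\mathcal V=\{\psi\in\cH:\ \Sym(\ket\psi\!\bra{z_0})\in\mathfrak g\}.
\]
We have just shown that $\ket{e_0+e_1,e_1}\in\mathcal V$. Taking commutators shows that $\mathcal V$ is invariant under every $M\in\mathfrak g$ with $\bra{z_0}M=0$. Among the operators \eqref{eq:controlled}, this applies to
\begin{itemize}
\item[(i)] $\Sym(s_{A_j}\otimes\ket b\!\bra b)$, if $b\ne0$;
\item[(ii)] $\Sym(\ket a\!\bra a\otimes s_{B_j})$, if $a$ is not a shift of $e_0$ or if $\bra0s=0$.
\end{itemize}
For aperiodic $b$ the operators (i) act on $\cH_A\otimes\ket b$ as $s_{A_j}$, hence irreducibly. The same is true of (ii) on $\ket a\otimes\cH_B$ when $a$ is aperiodic and is not a shift of $e_0$. Such an $a$ exists: take $e_0+e_1$ if $t\ge3$, and $2e_0$ if $d\ge3$. We conclude in turn that $\mathcal V$ contains $\cH_A\otimes\ket{e_1}$, then $\ket a\otimes\cH_B$ for this $a$, and then $\cH_A\otimes\ket b$ for every aperiodic $b$.

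Now let $(a,b)$ be any configuration with $b$ periodic that is not a translate of $z_0$. Choose $j$ with $b_j\neq0$ if $b\ne0$, and any $j$ otherwise. Put $m=b_j$, pick $m'\ne m$, and let $b'$ be $b$ with its $j$-th entry changed to $m'$. The operator $\Sym(\ket a\!\bra a\otimes(\ket m\!\bra{m'})_{B_j})$ is of type (ii). It maps $\ket{a,b'}$ to $\ket{a,b}$ plus a sum of vectors $\ket{a,b''}$, where each $b''$ is $b$ with two unequal entries exchanged. Reading entries as integers in $\{0,\dots,d-1\}$, the sum $\sum_\tau b_\tau e^{2\pi i\tau/t}$ vanishes for every periodic sequence. It becomes nonzero when one entry is changed or two unequal entries are exchanged. So $b'$ and all the $b''$ are aperiodic, and $\ket{a,b}\in\mathcal V$.

Thus $\mathcal V$ contains every basis vector that is not a translate of $\ket{z_0}$. Let $\phi_k$ be the component of $\ket{z_0}$ in $\cW_k$. It is nonzero because the $t$ translates of $z_0$ are distinct. A vector $\psi\in\cW_k$ orthogonal to $\phi_k$ is orthogonal to all these translates, so it lies in $\mathcal V$. Therefore
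\[
t\ket\psi\!\bra{\phi_k}=\Sym(\ket\psi\!\bra{z_0})\in\mathfrak g .
\]
These operators and their adjoints generate $\mathfrak{sl}(\cW_k)$.\qed

\subsection{Proof of Theorem \ref{thm:gap}}

We first fix notation and state two lemmas, which are proved in Secs.~\ref{sec:conv} and \ref{sec:irregular}.

Given $X$, put $\Delta(g)=\|g\cdot X-X\|_2$ for any unitary $g$ on $\cH$. Then $\Delta(gg')\le\Delta(g)+\Delta(g')$ and $\Delta(g^{-1})=\Delta(g)$. Phases cancel in \eqref{eq:conj}, so $\Delta(\Lambda_j(V))\le\delta(X)$ for $j=0,1$ and all $V\in\mathrm U(d^2)$.

Basis vectors of $\cH^{\otimes n}$ are labelled by $z=(\ba,\bb)$, where $\ba=(a^1,\dots,a^n)$ and $\bb=(b^1,\dots,b^n)$ belong to $\cR^n$. Matrix elements $X_\bp$ are labelled by pairs $\bp=(z,z')$. For a set $\Omega$ of pairs and a function $f$ on $\cR^2$ we put
\[
|X|_\Omega=\Big(\sum_{\bp\in\Omega}|X_\bp|^2\Big)^{1/2},\qquad
\partial f(\bp)=\sum_{i=1}^nf(a^i,b^i)-\sum_{i=1}^nf(a'^{\,i},b'^{\,i}).
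\]
A diagonal unitary $e^{if}$ multiplies $X_\bp$ by $e^{i\partial f(\bp)}$. If $g$ permutes the basis, then
\begin{equation}\label{eq:transport}
\big||X|_{g\Omega}-|X|_\Omega\big|\le\Delta(g).
\end{equation}

The first lemma controls a family of gates of arbitrarily long range at a cost independent of $t$. Let $\omega=e^{2\pi i/d}$ and $r\cdot a=\sum_jr_ja_j$. For $r\in\cR$ define
\[
E_r\ket{a,b}=\ket{a,\,b+r*a},\qquad(r*a)_\tau=r\cdot\sigma^\tau a .
\]

\begin{lemma}\label{lem:conv}
There is a constant $C=C(d)$ such that $\Delta(E_r)\le C\delta(X)$ for all $t$, $n$, $X$ and $r\in\cR$.
\end{lemma}

The second lemma disposes of configurations with too much structure. Let
\[
\mathcal E(a)=\#\{(j,k,l)\in\Z_t^3:\ a=\sigma^ja+\sigma^ka-\sigma^la\}.
\]
Call $\ba\in\cR^n$ \emph{free} if the $nt$ sequences $\sigma^\tau a^i$ are distinct. Call it \emph{$J$-regular} if it is free and $\mathcal E(a^i)\le Jt$ for all $i$. For $\cB\subset\cR^n$, let $Q_\cB$ be the projector on $\cH_A^{\otimes n}$ onto the span of the $\ket\ba$ with $\ba\in\cB$. A superscript $v\in\mathrm U(d)$ on an operator denotes conjugation by $v$ on every $A$ qudit. With $dv$ the Haar probability measure and $\|\cdot\|$ the operator norm, put
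\[
\nu(\cB)=\Big\|\int Q_\cB^v\,dv\Big\| .
\]

\begin{lemma}\label{lem:irregular}
Fix $d$ and $n$. For every $\eta>0$ there is $J$ such that the set $\cB_J$ of tuples that are not $J$-regular satisfies $\limsup_{t\to\infty}\nu(\cB_J)\le\eta$.
\end{lemma}

Suppose now that Theorem~\ref{thm:gap} fails for some $d$ and $n$. Then there is a sequence of pairs $(t,X)$ with
\begin{equation}\label{eq:contra}
\|X\|_2=1,\qquad\mathbb P_{\rho_n}X=0,\qquad\delta(X)\to0 .
\end{equation}
For each fixed $t$, $\delta$ is a norm on the finite-dimensional space $\ker\mathbb P_{\rho_n}$. Hence $t\to\infty$. All limits below are taken along this sequence.

Let $\Gamma$ be the group of order $n!\,t^n$ that acts on $\cR^n$ by permuting the $n$ sequences and shifting each separately. Free tuples are those with trivial stabiliser. The group $\Gamma^2$ acts on configurations by $(\pi_1,\pi_2)(\ba,\bb)=(\pi_1\ba,\pi_2\bb)$, and we identify its elements with the corresponding permutation matrices on $\cH^{\otimes n}$. An element $\pi\ne1$ of $\Gamma$ or $\Gamma^2$ moves at least $t$ coordinates. Consequently
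\begin{equation}\label{eq:fixed}
\text{the fraction of configurations fixed by $\pi\neq1$ is at most }d^{-t/2}.
\end{equation}
Since $|\Gamma|$ is polynomial in $t$, any fixed power of $|\Gamma|$ times $d^{-t/4}$ tends to zero.

\medskip\noindent\emph{Step 1: the support of $X$.} Let
\[
\Theta=\{(\pi z,z):\ \pi\in\Gamma^2,\ z=(\ba,\bb)\text{ with $\ba$ and $\bb$ free}\}.
\]
We show that, for any sequence with $t\to\infty$, $\|X\|_2=1$ and $\delta(X)\to0$,
\begin{equation}\label{eq:support}
|X|_{\Theta^c}\to0 .
\end{equation}

Fix $\eta$, take $J$ from Lemma~\ref{lem:irregular}, and let $Q=Q_{\cB_J}\otimes1$. Conjugating by $\Lambda_0(v\otimes1)$ gives $\|QX\|_2\le\|Q^vX\|_2+\delta(X)$ for every $v$. Since $\int\|Q^vX\|_2^2\,dv\le\nu(\cB_J)$, we get $\limsup\|QX\|_2\le\sqrt\eta$. The same bound holds for $XQ$.

Next consider the set $\Omega_J$ of pairs for which $\ba$ and $\ba'$ are both $J$-regular and $\ba\notin\Gamma\ba'$. Define
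\[
F_r(a,b)=\sum_{\tau\in\Z_t}\omega^{b_\tau}\,\omega^{r\cdot\sigma^\tau a}.
\]
For $\theta\in\mathbb C$, the diagonal unitary $\exp(i\operatorname{Re}(\theta F_r))$ equals $E_r^{-1}\Lambda_0(1\otimes v_\theta)E_r$, where $v_\theta\ket m=\exp(i\operatorname{Re}(\theta\omega^m))\ket m$. By Lemma~\ref{lem:conv},
\[
\sum_\bp|X_\bp|^2\,\big|e^{i\operatorname{Re}(\theta\,\partial F_r(\bp))}-1\big|^2\le(2C+1)^2\delta(X)^2 .
\]
Average over $\theta$ in a disc whose radius tends to infinity, and then over uniform $r\in\cR$. This gives
\begin{equation}\label{eq:detect}
2\sum_\bp|X_\bp|^2\,\Pr_r[\partial F_r(\bp)\ne0]\le(2C+1)^2\delta(X)^2 .
\end{equation}

Let $\bp\in\Omega_J$. Some $a^i$ is not a shift of any $a'^{\,j}$; otherwise, since $\ba$ is free, we would have $\ba\in\Gamma\ba'$. The $t$ distinct characters $r\mapsto\omega^{r\cdot\sigma^\tau a^i}$ then occur in $\partial F_r(\bp)$ with coefficients of modulus one. Orthogonality of characters yields $\E_r|\partial F_r(\bp)|^2\ge t$. It also yields $\E_r|F_r(a,b)|^4\le t\,\mathcal E(a)$ for all $a,b$. By the triangle inequality in $L^4$, $\E_r|\partial F_r(\bp)|^4\le(2n)^4Jt^2$. The Cauchy--Schwarz inequality now gives
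\[
\Pr_r[\partial F_r(\bp)\neq0]\ge\frac{(\E_r|\partial F_r(\bp)|^2)^2}{\E_r|\partial F_r(\bp)|^4}\ge\frac1{(2n)^4J}.
\]
By \eqref{eq:detect}, $|X|_{\Omega_J}\to0$.

The norm of $X$ outside the set $\{\ba'\text{ free},\ \ba\in\Gamma\ba'\}$ therefore has upper limit at most $2\sqrt\eta$. As $\eta$ is arbitrary, it tends to zero. Applying this to $\Lambda_0(S)\cdot X$, whose $\delta$ is at most $3\delta(X)$, gives the same conclusion for $\bb$ and $\bb'$. This proves \eqref{eq:support}.

\medskip\noindent\emph{Step 2: comparison with the Fourier basis.} Let $\cN=d^{2nt}$, and let $Y$ be obtained from $X$ by setting the entries outside $\Theta$ to zero. Then $Y=\sum_{\pi\in\Gamma^2}\pi\Phi_\pi$, where the $\Phi_\pi$ are diagonal and supported on configurations with trivial stabiliser. Different terms have disjoint supports, so
\[
\sum_\pi\|\Phi_\pi\|_2^2\le1,\qquad\tr\Phi_\pi=\langle\pi,Y\rangle,\qquad\|X-Y\|_2\to0 .
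\]
The Fourier transform of $\Z_d$, applied to every qudit, is a layer $\Lambda_0$ on each replica and commutes with $\Gamma^2$. Apply Step 1 to the Fourier conjugate of $X$ and conjugate back. We obtain $\hat Y=\sum_\pi\pi\Psi_\pi$ with
\[
\sum_\pi\|\Psi_\pi\|_2^2\le1,\qquad\tr\Psi_\pi=\langle\pi,\hat Y\rangle,\qquad\|X-\hat Y\|_2\to0 .
\]
Each $\Psi_\pi$ is a convolution operator: $\bra z\Psi_\pi\ket{z'}=\psi_\pi(z-z')$, with $\sum_z|\psi_\pi(z)|^2=\|\Psi_\pi\|_2^2/\cN$. Therefore
\begin{equation}\label{eq:overlap}
\langle\pi\Phi_\pi,\pi'\Psi_{\pi'}\rangle=\sum_z\overline{\Phi_\pi(z)}\;\psi_{\pi'}(\pi'^{-1}\pi z-z).
\end{equation}
For $\pi=\pi'$ this equals $\overline{\tr\Phi_\pi}\,\tr\Psi_\pi/\cN$. For $\pi\ne\pi'$, the map $z\mapsto\pi'^{-1}\pi z-z$ is a group homomorphism, and by \eqref{eq:fixed} its fibres have at most $\cN d^{-t/2}$ elements. By Cauchy--Schwarz, \eqref{eq:overlap} is then at most $d^{-t/4}\|\Phi_\pi\|_2\|\Psi_{\pi'}\|_2$ in modulus. These terms add up to at most $|\Gamma|^2d^{-t/4}\to0$.

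By \eqref{eq:fixed}, the Gram matrix of the unit vectors $\pi/\sqrt\cN$, $\pi\in\Gamma^2$, differs from the identity by $o(1)$ in operator norm. In particular, the map $X\mapsto(\langle\pi,X\rangle/\sqrt\cN)_\pi$ into $\ell^2(\Gamma^2)$ has norm $1+o(1)$. Writing $c_\pi=\langle\pi,X\rangle/\sqrt\cN$, we find
\[
1=\langle Y,\hat Y\rangle+o(1)=\frac1\cN\sum_\pi\overline{\langle\pi,Y\rangle}\,\langle\pi,\hat Y\rangle+o(1)=\sum_\pi|c_\pi|^2+o(1).
\]
Put $X_0=\sum_\pi c_\pi\pi/\sqrt\cN$. Both $\langle X_0,X\rangle$ and $\|X_0\|_2^2$ tend to one, so $\|X-X_0\|_2\to0$.

\medskip\noindent\emph{Step 3: coupling the two sublattices.} The elements $(\pi_1,\pi_1)$ commute with $g^{\otimes n}$ for $g\in G_t$. By \eqref{eq:contra} their coefficients $c_\pi$ vanish. Let $E$ be the layer $\ket{a,b}\mapsto\ket{a,b+a}$, and let $\pi=(\pi_1,\pi_2)$ with $\pi_1\ne\pi_2$. Then $E\cdot\pi$ is the permutation
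\[
(\ba,\bb)\mapsto\big(\pi_1\ba,\ \pi_2\bb+\pi_1\ba-\pi_2\ba\big).
\]
It agrees with any given $\pi'=(\pi_1',\pi_2')\in\Gamma^2$ on a fraction at most $d^{-t/2}$ of the configurations. Indeed, if $\pi_2'=\pi_2$, agreement requires $\pi_1\ba=\pi_2\ba$. If $\pi_2'\neq\pi_2$, then for each $\ba$ it confines $\bb$ to a coset of $\{\bb:\pi_2\bb=\pi_2'\bb\}$. In both cases \eqref{eq:fixed} applies.

Hence $|\langle\pi',E\cdot\pi\rangle|\le\cN d^{-t/2}$, and
\[
|\langle X_0,E\cdot X_0\rangle|\le|\Gamma|^2d^{-t/2}\sum_\pi|c_\pi|^2\to0 .
\]
It follows that $\langle X,E\cdot X\rangle\to0$, that is, $\Delta(E)\to\sqrt2$. This contradicts $\Delta(E)\le\delta(X)\to0$.\qed

\subsection{Proof of Lemma \ref{lem:conv}}\label{sec:conv}

As in \cite{Burger,Shalom}, we sort the characters of an abelian group according to valuations and move the classes around with a few fixed generators. Here the abelian group consists of the translation-invariant quadratic phases. We write $\delta=\delta(X)$, and the constants in $O(\delta)$ depend only on $d$.

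To a pair $\bp$ attach four $t$-periodic sequences with values in $\Z_d$, indexed by $j\in\Z$:
\[
\alpha_j=\partial\sum_\tau a_\tau a_{\tau+j},\quad
\alpha'_j=\partial\sum_\tau b_\tau b_{\tau+j},\quad
\beta_j=\partial\sum_\tau a_\tau b_{\tau+j},\quad
\beta'_j=\partial\sum_\tau b_\tau a_{\tau+j}=\beta_{-j}.
\]
Let $E:(a,b)\mapsto(a,b+a)$ and $E':(a,b)\mapsto(a+b,b)$. Both are layers $\Lambda_0$. Together with $D$ from \eqref{eq:D}, they act as follows:
\begin{equation}\label{eq:action}
\begin{aligned}
E&:\ (\alpha,\alpha',\beta,\beta')\mapsto(\alpha,\ \alpha+\alpha'+\beta+\beta',\ \beta+\alpha,\ \beta'+\alpha),\\
E'&:\ (\alpha,\alpha',\beta,\beta')\mapsto(\alpha+\alpha'+\beta+\beta',\ \alpha',\ \beta+\alpha',\ \beta'+\alpha'),\\
D&:\ (\alpha_j,\alpha'_j,\beta_j,\beta'_j)\mapsto(\alpha_j,\ \alpha'_j,\ \beta_{j-2},\ \beta'_{j+2}).
\end{aligned}
\end{equation}
Let $\Omega$ be the set of pairs for which the four sequences are not all zero. It is invariant under the three maps. We claim that
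\begin{equation}\label{eq:Omega}
|X|_\Omega=O(\delta).
\end{equation}

Define $\val\alpha=\min\{j\ge0:\alpha_j\ne0\}$, and likewise for the other sequences. By periodicity, the valuation is infinite only for the zero sequence. Split $\Omega$ into $\Omega_{\rm low}$, where some valuation is at most $1800$, and the remainder $\Omega_{\rm high}$. Both parts are invariant under $E$ and $E'$, since these act invertibly and linearly at each $j$.

\emph{Low valuations.} The diagonal unitary $\omega^{\sum_\tau a_\tau b_{\tau+j}}$ is a layer $\Lambda_j$. For $0\le j\le1800$ it has $\Delta=O(\delta)$ by \eqref{eq:D}. It multiplies $X_\bp$ by $\omega^{\beta_j}$, so $|X|_{\{\beta_j\ne0\}}=O(\delta)$. Using $-j$ in place of $j$ gives the same for $\beta'_j$. If $\alpha_j\neq0$ at $\bp$, then $\beta_j\ne0$ at $\bp$ or at $E\bp$. The same holds for $\alpha'_j$ with $E'$. By \eqref{eq:transport}, $|X|_{\Omega_{\rm low}}=O(\delta)$.

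\emph{High valuations.} For each of the five couples
\[
(\beta,\alpha),\quad(\beta,\alpha'),\quad(\beta',\alpha),\quad(\beta',\alpha'),\quad(\beta,\beta'),
\]
consider the \emph{tie set} of all $\bp\in\Omega_{\rm high}$ at which the two valuations are finite and equal. On $\Omega_{\rm high}$ we have $\beta_j=0$ for $|j|\le1800$. Hence, for $0\le m<900$, the map $D^m$ increases $\val\beta$ by $2m$, decreases $\val\beta'$ by $2m$, and fixes the other two valuations. For a tie set $T$, the $900$ sets $D^mT$ are therefore disjoint subsets of $\Omega$. One of them has $|X|_{D^mT}\le|X|_\Omega/30$, and \eqref{eq:transport} gives
\begin{equation}\label{eq:tie}
|X|_T\le\tfrac1{30}|X|_\Omega+1800\,\delta .
\end{equation}

Let $\mathcal T$ be the union of the five tie sets. Take $\bp\in\Omega_{\rm high}\setminus\mathcal T$, and let $j$ be the least of its four valuations. There are three cases.
\begin{itemize}
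\item If $\val\alpha=j$, then $\val\beta>j$. At $E\bp$ both $\alpha$ and $\beta$ have valuation $j$.
\item If $\val\alpha'=j$, then in the same way $\alpha'$ and $\beta$ have valuation $j$ at $E'\bp$.
\item Otherwise exactly one of the four sequences has valuation $j$, and it is $\beta$ or $\beta'$. At $E\bp$ this sequence and $\alpha'$ both have valuation $j$.
\end{itemize}
Thus $\Omega_{\rm high}\subset\mathcal T\cup E^{-1}\mathcal T\cup E'^{-1}\mathcal T$. By \eqref{eq:transport} and \eqref{eq:tie},
\[
|X|_{\Omega_{\rm high}}\le3|X|_{\mathcal T}+2\delta\le\tfrac12|X|_\Omega+O(\delta).
\]
Together with the bound on $\Omega_{\rm low}$, this proves \eqref{eq:Omega}.

Finally, the diagonal unitary $\omega^{b\cdot(r*a)}$ multiplies $X_\bp$ by $\omega^{\sum_jr_j\beta'_j}$, which equals one outside $\Omega$. So it has $\Delta\le2|X|_\Omega=O(\delta)$, uniformly in $r$. Conjugation by the Fourier transform on the $B$ qudits, a single layer, turns it into $E_r$.\qed

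\subsection{Proof of Lemma \ref{lem:irregular}}\label{sec:irregular}

The set function $\nu$ is monotone and subadditive. By invariance of the Haar measure, for any $v_1,\dots,v_m\in\mathrm U(d)$,
\begin{equation}\label{eq:finite}
\nu(\cB)\le\Big\|\frac1m\sum_{\mu=1}^mQ_\cB^{v_\mu}\Big\| .
\end{equation}
We also use the following bound for positive operators $R_1,\dots,R_k$:
\begin{equation}\label{eq:cotlar}
\Big\|\sum_iR_i\Big\|\le\max_i\|R_i\|+k\max_{i\ne j}\|R_iR_j\|^{1/2}.
\end{equation}
To see it, note that the left-hand side is the norm of the block matrix $(R_i^{1/2}R_j^{1/2})_{i,j}$, and that $\|R_i^{1/2}R_j^{1/2}\|^2$ is the spectral radius of $R_iR_j$.

\emph{Equalities between entries.} Let $P=\sum_k\ket{kk}\!\bra{kk}$ on two qudits. We claim that
\begin{equation}\label{eq:eps}
\epsilon_\ell:=\Big\|\int(P^v)^{\otimes\ell}\,dv\Big\|\to0\qquad(\ell\to\infty).
\end{equation}
The range of $P$ is a proper subspace of the symmetric square of $\mathbb C^d$, which is irreducible under $v\otimes v$. So no nonzero vector lies in the range of every $P^v$. By real analyticity, a given nonzero vector lies in the range of $P^v$ only for a null set of $v$. For independent Haar samples $v_0,\dots,v_d$, each new range thus lowers the dimension of the running intersection until it is zero, almost surely. Since $P$ has rank $d$, we get $\|P^{v_0}\cdots P^{v_d}\|<1$ almost surely. Now $\epsilon_\ell^{d+1}\le\E\|P^{v_0}\cdots P^{v_d}\|^\ell$, and dominated convergence gives \eqref{eq:eps}.

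\emph{Choice of bases.} Put $\eta'=\eta/n^2$ and fix $\ell$ with $\epsilon_\ell<\eta'$. By the law of large numbers we can fix $m\ge\max(2,1/\eta')$ and Haar samples $v_1,\dots,v_m$ such that
\begin{equation}\label{eq:bases}
\Big\|\frac1m\sum_\mu(P^{v_\mu})^{\otimes\ell}\Big\|\le\eta',\qquad
q:=\max_{\mu\ne\mu'}\max_{k,l}|\bra kv_\mu^\dagger v_{\mu'}\ket l|<1 .
\end{equation}
None of these choices depends on $t$.

\emph{Coincidences between replicas.} Fix $i\neq j$ and let $\cB^s=\{\ba:a^j=\sigma^sa^i\}$, $s\in\Z_t$. The projector $Q_{\cB^s}$ is the product of $t$ copies of $P$. They act on the pairs of qudits $(i,\tau+s),(j,\tau)$, where the first label is the replica. Partition $\bigcup_s\cB^s$ into disjoint subsets of the $\cB^s$, with projectors $Q_s\le Q_{\cB^s}$, and put $R_s=m^{-1}\sum_\mu Q_s^{v_\mu}$. For $t\ge\ell$, \eqref{eq:bases} gives $\|R_s\|\le\eta'$.

Let $s\ne s'$. Then $Q_s^{v_\mu}Q_{s'}^{v_\mu}=0$. For $\mu\ne\mu'$, consider the $t$ triples of qudits $(i,\tau+s),(j,\tau),(i,\tau+s')$. Each meets at most two others, so we can select at least $t/3$ disjoint ones. On three qudits, $P^{v_\mu}_{12}P^{v_{\mu'}}_{23}$ is block diagonal with respect to the basis $v_\mu\ket k$ of the first qudit and the basis $v_{\mu'}\ket l$ of the third. Its blocks have norms $|\bra kv_\mu^\dagger v_{\mu'}\ket l|\le q$. Keeping only the copies of $P$ inside the selected triples, we obtain $\|Q_s^{v_\mu}Q_{s'}^{v_{\mu'}}\|\le q^{t/3}$. Hence $\|R_sR_{s'}\|\le q^{t/3}$. By \eqref{eq:finite} and \eqref{eq:cotlar},
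\begin{equation}\label{eq:collision}
\nu\Big(\bigcup_s\cB^s\Big)\le\eta'+t\,q^{t/6}.
\end{equation}

\emph{Small sets.} Let $\mathcal S\subset\cR$ have at most $q^{-t/2}$ elements, and let $Q$ be the projector onto $\{a^i\in\mathcal S\}$. For $\mu\ne\mu'$ the entries of $(v_\mu^\dagger v_{\mu'})^{\otimes t}$ have modulus at most $q^t$. So $\|Q^{v_\mu}Q^{v_{\mu'}}\|\le|\mathcal S|q^t\le q^{t/2}$, and
\begin{equation}\label{eq:small}
\nu(\{a^i\in\mathcal S\})\le\eta'+q^{t/4}.
\end{equation}
Fix $y\in(0,1)$ with $d^{3y}\le q^{-1/2}$, and then an integer $h$ with $(1-y^3)^h\le y$. We take $J=9h$.

\emph{Periodic sequences.} A periodic sequence is invariant under $\sigma^{t/p}$ for some prime $p$ dividing $t$. For a given $p$, this forces equal entries on $t/p$ disjoint pairs of sites, so the corresponding set has $\nu\le\epsilon_{t/p}$. By \eqref{eq:eps}, the primes $p\le1/y$ contribute $o(1)$ in total. The larger primes account for at most $t\,d^{yt}$ sequences.

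\emph{Aperiodic sequences with $\mathcal E(a)>Jt$.} In a solution $(j,k,l)$ of $a=\sigma^ja+\sigma^ka-\sigma^la$, any two indices determine the third, by aperiodicity. A given residue therefore occurs in at most $3t$ solutions, and a solution shares a residue with at most $9t$ solutions. Choosing greedily, we find $h$ solutions whose sets $\{j,k,l\}$ are pairwise disjoint.

We count the sequences that satisfy $h$ given relations of this kind by the random subset argument used for locally decodable codes \cite{KT}. Put each site of $\Z_t$ in a set $T$ independently with probability $y$. Call $\tau$ \emph{covered} if $\tau+j,\tau+k,\tau+l\in T$ for one of the $h$ triples. In that case $a_\tau=a_{\tau+j}+a_{\tau+k}-a_{\tau+l}$ is determined by the entries on $T$. Since the triples are disjoint, $\tau$ is uncovered with probability at most $(1-y^3)^h\le y$. Hence, for some $T$, the sites that are in $T$ or uncovered number at most $2yt$, and the entries on them determine $a$. Summing over the choices of triples, we find at most $t^{3h}d^{2yt}$ aperiodic sequences with $\mathcal E(a)>Jt$.

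\emph{Conclusion.} For large $t$ we have $t\,d^{yt}+t^{3h}d^{2yt}\le d^{3yt}\le q^{-t/2}$. So \eqref{eq:small} applies to the union of the two families just counted. A tuple that is not $J$-regular has a coincidence between two replicas, or a periodic component, or an aperiodic component with $\mathcal E>Jt$. Summing \eqref{eq:collision} over pairs of replicas and \eqref{eq:small} over replicas gives
\[
\limsup_{t\to\infty}\nu(\cB_J)\le\Big(\binom n2+n\Big)\eta'\le\eta ,
\]
as required.\qed

\subsection{Proofs of Corollaries \ref{cor:ramp}--\ref{cor:moments}}

Suppose that $\delta(\xi)\ge\kappa\|\xi\|$ on $\ker\mathbb P_\rho$. By Lemma~\ref{lem:compare}, $\mathbb T_\rho^2$ has norm at most $e^{-\gamma\kappa^2/2}$ on this invariant subspace. Since $\lfloor L/2\rfloor\ge(L-1)/2$,
\begin{equation}\label{eq:final}
|\tr\mathbb T_\rho^L-\tr\mathbb P_\rho|\le\dim\rho\;e^{-\gamma\kappa^2(L-1)/4}.
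\end{equation}

\medskip\noindent\emph{Corollary \ref{cor:ramp}.} Use \eqref{eq:moments} and \eqref{eq:final} with $\rho=\rho_1$ and $\kappa=\kappa_1$ from Theorem~\ref{thm:gap}. The trace of $\mathbb P_{\rho_1}$ is the dimension of the commutant of $G_t$. For $(d,t)\ne(2,2)$ it equals $t$, by Theorem~\ref{thm:group} and Schur's lemma. For $t=2$ the commutant of the layers $\Lambda_0(V)=V\otimes V$ is already spanned by $1$ and $\Pi$, so the dimension is again $t$. We may take $c=\gamma\kappa_1^2/4$.\qed

\medskip\noindent\emph{Corollary \ref{cor:law}.} Let the layers act simultaneously for all $t\in I$, and let $G\subset\prod_{t\in I}G_t$ be the closed group they generate. It projects onto each $G_t$. Its Lie algebra is reductive, so it has an ideal isomorphic to $\bigoplus_k\mathfrak{su}(N_k)$ for each $t\in I$. The quantity $d^{2t}/t$ at least doubles when $t$ increases by one. By \eqref{eq:dims}, different times thus have no sector dimension in common, and these ideals share no simple factor. Counting dimensions gives $G=\prod_{t\in I}G_t$.

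The proof of Lemma~\ref{lem:compare} uses only that $\Lambda_0$ and $\Lambda_1$ are homomorphisms agreeing on $H$, so it applies to $G$. In a nontrivial irreducible representation $\delta$ is a norm, whence $\E\,\rho(g_L\cdots g_1)=\mathbb T_\rho^L\to0$. By the Peter--Weyl theorem, as in \cite{KI}, the law of $g_L\cdots g_1$ converges weakly to the Haar measure of $G$. The statement follows from \eqref{eq:walk}.\qed

\medskip\noindent\emph{Corollary \ref{cor:moments}.} The case $n=n'=0$ is trivial. Otherwise let $\rho(g)=g^{\otimes n}\otimes\bar g^{\otimes n'}$, so that the moment in question is $\tr\mathbb T_\rho^L$. For $V$ Haar distributed in $\SU(N)$ and $0\le m,m'<N$,
\[
\E\big[(\tr V)^m\,(\overline{\tr V})^{m'}\big]=\delta_{mm'}\,m!\,.
\]
For $m\ne m'$ this follows by multiplying $V$ by $e^{2\pi i/N}$, and for $m=m'$ from Schur--Weyl duality. These are the moments of a standard complex Gaussian. By Theorem~\ref{thm:group} and \eqref{eq:dims}, $\tr\mathbb P_\rho=\int\tr\rho(g)\,dg$ is therefore the corresponding moment of a sum of $t$ independent such Gaussians, namely $\delta_{nn'}n!\,t^n$.

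For $n=n'$ we have $\rho\cong\rho_n$, and \eqref{eq:final} applies with $\kappa=\kappa_n$. For $n\neq n'$ there are no invariant vectors. A product of special unitary groups has no nontrivial character, so every nonzero invariant subspace of $\rho$ has dimension at least two. Given a unit vector $\xi$, view $X=\ket\xi\!\bra\xi$ as a vector of $\rho\otimes\bar\rho\cong\rho_{n+n'}$. Its average $\bar X$ over $G_t$ is a density matrix with invariant eigenspaces, so its eigenvalues are at most $1/2$. Hence $\|\bar X\|_2^2\le1/2$ and $\|X-\bar X\|_2^2\ge1/2$. Theorem~\ref{thm:gap} gives
\[
2\delta(\xi)\ge\delta(X)\ge\kappa_{n+n'}/\sqrt2 ,
\]
and \eqref{eq:final} applies again with a constant independent of $t$.

If $t\to\infty$ and $t/L\to0$, the error tends to zero for all fixed $n,n'$. The central limit theorem follows by the method of moments.\qed

\section{Discussion of the results and of their limits}\label{sec:disc}

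\subsection{Both gates must be interacting}\label{sec:necessary}

Suppose that $U=S(v\otimes v')$, and let $t\ge4$ be even. Let $\mathcal A$ be the commutant of all the layers $\Lambda_j(V)$ with $j$ odd. Conjugation by $\Lambda_0(S)$ sends $\Lambda_j(V)$ to $\Lambda_{-j}(SVS)$, so it preserves $\mathcal A$. By \eqref{eq:walk}, $\mathbb T_{\rho_1}$ acts on $\mathcal A$ as this conjugation, and thus has at least $\dim\mathcal A$ unimodular eigenvalues.

The layers with odd $j$ do not couple the qudits $\{A_{\rm even},B_{\rm odd}\}$ to the qudits $\{A_{\rm odd},B_{\rm even}\}$. Hence $\mathcal A$ contains $\Pi$ and the translations by two steps of either family separately. These generate $t^2/2$ linearly independent permutation operators. Along a sequence of sizes $L$ for which the $L$-th powers of all unimodular eigenvalues tend to one, we find
\[
\limsup_{L\to\infty}K(t,L)\ge t^2/2>t .
\]
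If $W$ is not interacting, the same argument applies with $j$ even. So, for dual-unitary gates and disorder as in Assumption B, \eqref{eq:old} holds for all $t$ \emph{if and only if} both gates are interacting.

\subsection{The restrictions on the moments}\label{sec:exception}

By \eqref{eq:walk}, $|Z(t,L)|\le d^{2t}$. The value $n!\,t^n$ exceeds $d^{4nt}$ for large $n$, so some upper bound on $n$ in Corollary~\ref{cor:moments} is unavoidable.

The case $d=t=2$ is a true exception. Here $\cW_1$ is the antisymmetric square of $\mathbb C^4$, and the wedge product is a nondegenerate bilinear form on it, invariant under $\Lambda_0(\SU(4))$. Under $H$, the space $\cW_1$ splits into two inequivalent self-dual irreducible representations, which must be orthogonal for this form. They are the eigenspaces of the exchange $A_0\leftrightarrow A_1$, so the exchange preserves the form. It also conjugates $\Lambda_0(V)$ into $\Lambda_1(V)$. Thus $G_2$ fixes a vector in $\cW_1\otimes\cW_1$. The projector onto this vector is invariant under $\rho_2$, in addition to the eight independent invariants of $\SU(\cW_0)\times\SU(\cW_1)$. By \eqref{eq:final}, $\lim_{L}\E|Z(2,L)|^4\ge9$, whereas the CUE value is $8$.

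\subsection{Spatially inhomogeneous interactions}

Corollaries~\ref{cor:ramp}--\ref{cor:moments} remain valid when the gates $U_x,W_x$ depend on the position and are taken from a fixed finite set of interacting dual-unitary gates. Indeed, the proof of Lemma~\ref{lem:compare} applies unchanged to a product $\mathbb T_{x+1}\mathbb T_x$ of two different transfer matrices, with $\ell$ the largest word length over the set. The projector $\mathbb P_\rho$ and Theorems~\ref{thm:group} and \ref{thm:gap} do not depend on the gates.

\subsection{Open questions}

The proof of Theorem~\ref{thm:gap} is by contradiction and, as written, gives no numerical value for $\kappa_n$. The restriction to times of order $L$ comes from the factor $\dim\rho$ in \eqref{eq:final}. Longer times, and in particular the Heisenberg time $d^{2L}$, would require information on the bulk of the spectrum of the transfer matrix. Finally, we have not treated time-reversal invariant circuits or disorder along a single axis, both discussed in \cite{BKP21}. In these cases the disorder is singular and Assumption B fails.

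\end{document}
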